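\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\cdbc}[1]{{D}^b_c(#1)}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

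\begin{document}

\title[Indecomposability and deformations]{Indecomposability of derived categories is not a deformation invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth families of complex projective varieties whose special fibre has semiorthogonally indecomposable derived category, while every other fibre has an exceptional object. They exist in each dimension at least ten, and their fibres are minimal and of general type. Locally on the base, any closed subset occurs as the locus of indecomposable fibres. The proof rests on a criterion of indecomposability for $n$-folds in terms of $(n-1)$-forms defined near the canonical base locus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small \tableofcontents}

\section*{Introduction}

A basic problem about semiorthogonal decompositions is to tell, from the geometry of a variety $X$, whether $\cdbc{X}$ has a nontrivial one. The main tool is the theorem of Kawatani and Okawa \cite{KO}: if $X$ is smooth and projective, one of the two components of any decomposition is supported on the base locus of $|\omega_X|$. Lin \cite{Lin} refined it by means of paracanonical systems. Spence \cite{Spe} extended it to Cohen--Macaulay varieties, and L\'opez Mart\'{\i}n and Sancho de Salas \cite{LS} to arbitrary proper schemes.

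For smooth complex projective varieties of dimension one or two the problem is now solved, through the work of Okawa \cite{Oka11,Oka23}, Kawatani and Okawa \cite{KO}, and Pirozhkov \cite{Pir25}. The category $\cdbc{X}$ is indecomposable if and only if $\omega_X$ is nef and $H^i(X,\OO_X)\neq 0$ for some $i>0$. In particular, the answer depends only on the deformation class of $X$.

Whether this last feature persists in higher dimension determines what kind of classification one can hope for. Bastianelli, Belmans, Okawa and Ricolfi showed that the locus of indecomposable fibres of a smooth projective family is closed, granting a conjecture on the moduli spaces constructed in \cite{BOR}. They asked under which conditions one indecomposable fibre forces all fibres to be indecomposable \cite[Question C]{BBOR}. They noted that this fails for Enriques surfaces in characteristic $2$, where the geometric genus can jump. In characteristic zero all global differential forms extend to nearby fibres, and we know of no earlier counterexample among smooth projective varieties.

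We show that deformation invariance fails over $\bC$, and that any closed subset can be the locus of indecomposable fibres.

\medskip
\noindent{\bf Theorem} (Theorem \ref{t:main}). {\em Let $V$ be a smooth complex projective variety, $T$ an affine variety and $T_0\subset T$ a nonempty closed subset. After replacing $T$ by an open neighbourhood of $T_0$, there is a smooth projective morphism $\cX\to T$, with connected fibres $X_t$ of dimension $\dim V+10$, such that:
\begin{enumerate}
\item If $t\in T_0$, then $\cdbc{X_t}$ is indecomposable.
\item If $t\notin T_0$, then $\cdbc{X_t}$ has a nontrivial semiorthogonal decomposition with a component equivalent to $\cdbc{V}$.
\item For every $t$, the bundle $\omega_{X_t}$ is semiample and big, and it has a nonzero section.
\end{enumerate}}
\medskip

Thus no invariant of smooth projective deformations can characterize indecomposability. This applies to the diffeomorphism type, the Chern and Hodge numbers, the plurigenera and the Gromov--Witten invariants. Statement (1) excludes all decompositions, including those with a phantom component, which numerical invariants do not see.

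The canonical base locus of the special fibre necessarily contains the limit of the supports of the components in (2). To prove (1) we therefore need a way to shrink the support of a component further, inside the base locus. On a smooth $n$-fold one has $\Omega^{n-1}_X\simeq \cT_X\otimes\omega_X$, so an $(n-1)$-form is a vector field with coefficients in $\omega_X$, and it makes sense to say that it is tangent to a closed subset.

\medskip
\noindent{\bf Theorem} (Theorem \ref{t:criterion}). {\em Let $X$ be a smooth complex projective variety of dimension $n$, and let $Z$ be the support of an admissible subcategory of $\cdbc{X}$. If $\codim Z\geq 2$, then every $(n-1)$-form that is regular on a neighbourhood of $Z$ is tangent to $Z$.}
\medskip

The analogous statement for $n$-forms is due to Pirozhkov \cite[Section 5]{Pir20}, following \cite{KO}. Our proof starts from his idea of using the vanishing of a Hochschild homology group of the subcategory, in the form given by Kuznetsov \cite{Kuz09}. We apply it one degree further, to an Atiyah class. The forms are allowed to have poles away from $Z$, so they need not extend to nearby fibres.

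The families are modelled on the degeneration of $\OO(-1)^{\oplus2}$ to $\OO\oplus\OO(-2)$ on $\bP^1$. The first bundle is acyclic, which helps to produce exceptional objects. The total space of the second has a vector field transverse to the zero section, which rules out admissible subcategories. To obtain both effects on a minimal variety, we twist this model over a surface with $p_g=q=0$ that is isotrivially fibred in curves of genus $3$. These curves carry two theta characteristics, one acyclic and one globally generated. The first gives the remaining vanishing on the general fibre, and the second gives the coefficients of the vector field on the special fibre.

We do not settle the question in dimensions $3$ to $9$. All our varieties are minimal, so they are also compatible with the conjecture of \cite{KO} that indecomposability implies minimality, which Wu and Zhang \cite{WZ} have proved in dimensions three and four.

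\subsubsection*{Conventions}
We work over $\bC$. Varieties are irreducible, points are closed, and neighbourhoods are Zariski open. We write $\cdbc{X}$ for the bounded derived category of coherent sheaves and $\cT_X$ for the tangent bundle. A line bundle and its pullbacks are denoted by the same symbol. A sheaf is \emph{acyclic} if all its cohomology groups vanish, including $H^0$.

\section{Preliminaries}

\subsection{Semiorthogonal decompositions and their kernels}
Let $X$ be a smooth projective variety. A semiorthogonal decomposition (SOD) $\cdbc{X}=\langle\cA,\cB\rangle$ consists of two strictly full triangulated subcategories that generate $\cdbc{X}$ and satisfy $\Hom(\cB,\cA)=0$. The category is \emph{indecomposable} if $\cA=0$ or $\cB=0$ in every SOD. Both components of a SOD are admissible \cite{BK}, and every admissible subcategory is the first component of some SOD.

The \emph{support} of an admissible subcategory is the union of the supports of its objects. It is closed, being the support of the projection of a classical generator of $\cdbc{X}$. It is empty only for the zero subcategory.

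\begin{thm}[{\cite{KO}, \cite[Corollary 2.4]{LS}}]\label{t:KO}
In any SOD $\cdbc{X}=\langle\cA,\cB\rangle$, the support of one of the two components is contained in $\Bs|\omega_X|$.
\end{thm}

For $F\in\cdbc{X\times X}$ put $\Phi_F=\bR p_{2*}(F\otimes^{\mathbb L} p_1^*(-))$. We write $F\circ F'$ for the convolution, which is a kernel of $\Phi_F\circ\Phi_{F'}$. The object $\Phi_F(\OO_x)$ is the derived restriction of $F$ to $\{x\}\times X$, so $\Phi_F=0$ implies $F=0$.

Given a SOD $\langle\cA,\cB\rangle$, there is an exact triangle
\begin{equation}\label{e:kernels}
R\longrightarrow\OO_\Delta\overset{p}{\longrightarrow}P\longrightarrow R[1]
\end{equation}
in $\cdbc{X\times X}$ such that $\Phi_R$ and $\Phi_P$ are the projections onto $\cB$ and $\cA$, respectively (\cite[Theorem 7.1]{Kuz11}, \cite[Section 3]{Kuz09}).

\begin{lem}\label{l:kernels}
Let $Z$ be the support of $\cA$. Then:
\begin{enumerate}
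\item $\supp(P)\subseteq Z\times Z$ and $p_2(\supp(P))=Z$.
\item $\Hom(R,P\otimes p_2^*\omega_X[i])=0$ for all $i$.
\item $\Hom(P,R\otimes p_2^*\omega_X[i])=0$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The object $\Phi_P(\OO_x)$ lies in $\cA$, so it is supported on $Z$. It is zero if $x\notin Z$, since then $\OO_x\in{}^\perp\cA=\cB$. Moreover, any $a\in\cA$ is isomorphic to $\Phi_P(a)$, so it is supported on $p_2(\supp(P))$.

(2) The triangle \eqref{e:kernels} gives morphisms $F\circ R\to F$, natural in $F$, with cone $F\circ P$. For $F=R$ this morphism is invertible, because $R\circ P=0$. For $F=P\otimes p_2^*\omega_X[i]$ its source is zero, because $\Phi_F$ vanishes on $\cB$. By naturality, every morphism from the first object to the second is zero.

(3) Put $R'=R\otimes p_1^*\omega_X^{-1}$. By Serre duality on $X\times X$, we have to show that $\Hom(R',P[i])=0$ for all $i$. Consider now the natural morphisms $R\circ F\to F$. For $F=R'$ this is invertible, as $\Phi_{R'}$ takes values in $\cB$. For $F=P[i]$ the source is zero. We conclude as before.
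\end{proof}

\subsection{Fully faithful functors from subvarieties}
The following is a standard source of admissible subcategories. Pirozhkov \cite{Pir26} uses the case where $V$ is a point to obtain an exceptional object supported on an Enriques surface.

\begin{lem}\label{l:ff}
Let $\iota\colon Z\hookrightarrow X$ be a closed immersion of smooth projective varieties with normal bundle $N$, and let $q\colon Z\to V$ be a smooth morphism onto a smooth projective variety. Assume that, for every fibre $F$ of $q$, one has $\bR\Gamma(F,\OO_F)=\bC$ and $\bigwedge^jN|_F$ is acyclic for all $j>0$. Then $\iota_*q^*\colon\cdbc{V}\to\cdbc{X}$ is fully faithful, and its image is admissible.
\end{lem}

\begin{proof}
The functor sends $\OO_v$ to $\OO_F$, where $F=q^{-1}(v)$. The bundle $N_{F/X}$ is an extension of $N|_F$ by the trivial bundle with fibre $\cT_{V,v}$. The hypotheses then give $\bR\Gamma(F,\bigwedge^bN_{F/X})=\bigwedge^b\cT_{V,v}$, placed in degree zero. By the local-to-global spectral sequence, $\Ext^b_X(\OO_F,\OO_F)\simeq\bigwedge^b\cT_{V,v}$.

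So the images of the skyscraper sheaves are simple, they have no self-extensions in degrees outside $[0,\dim V]$, and they have pairwise disjoint supports. By the criterion of Bondal and Orlov \cite[Theorem 1.1]{BO}, the functor is fully faithful. Its image is admissible because it has both adjoints.
\end{proof}

\subsection{Projective models of vector bundles}\label{ss:model}
We shall need to reproduce a neighbourhood of the zero section of a vector bundle inside a projective variety with many canonical forms. A related globalization of local models, over an abelian variety, is used in \cite{ZZ}.

Let $B$ be a smooth projective variety, $L_1,\dots,L_r$ semiample line bundles on $B$, and $w_1,\dots,w_r$ positive integers, with $r\geq1$. Let $U$ be the total space of $\bigoplus L_i^{-1}$, with $\mathbb G_m$ acting on the $i$-th summand with weight $w_i$. A section of $L_i^j$ is a function on $U$ of weight $jw_i$. Hence there are functions $h_1,\dots,h_m$ on $U$, of the same weight $d>0$, whose common zero set is the zero section. By the graded Nakayama lemma, they define a finite morphism $U\to B\times\bA^m$. Replacing them by powers, we can make $d$ as large as we wish while keeping $m$ fixed.

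The quotient
\[
\widehat U=\bigl(U\times(\bA^{m+1}-\{0\})\bigr)/\mathbb G_m
\]
is the total space of $\bigoplus L_i^{-1}\boxtimes\OO(w_i)$ over $B\times\bP^m$, and each $h_i$ is a section of $\OO(d)$ on it. For forms $s_1,\dots,s_m$ of degree $d$ on $\bP^m$ we put
\[
U_s=\{h_1=s_1,\dots,h_m=s_m\}\subset\widehat U.
\]
The \emph{core} of $U_s$ is its intersection with the zero section of $\widehat U$.

\begin{lem}\label{l:model}
For general $s=(s_1,\dots,s_m)$ the following hold.
\begin{enumerate}
\item $U_s$ is a smooth projective variety of the same dimension as $U$, and it is finite over $B\times\bP^m$.
\item $\omega_{U_s}\simeq(\omega_B\otimes L_1\otimes\dots\otimes L_r)\boxtimes\OO(e)$, where $e=md-m-1-\sum w_i$.
\item The core is the disjoint union of the varieties $B\times\{a\}$, where $a$ runs over the $d^m$ common zeros of the $s_i$. Some neighbourhood of the core has an \'etale $B$-morphism to $U$, under which the core is the preimage of the zero section.
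\end{enumerate}
\end{lem}

\begin{proof}
Over an affine chart $\bA^m\subset\bP^m$, the scheme $U_s$ is the fibre product of $h\colon U\to\bA^m$ and $s\colon\bA^m\to\bA^m$. It is therefore finite over $B\times\bP^m$. General forms $s_i$ meet transversally in $d^m$ points. Choose a chart containing these points. Then $s$ is \'etale at each of them, which gives (3).

Since $\OO(d)$ is generated by the forms of degree $d$, Bertini's theorem shows that $U_s$ is smooth of codimension $m$ in $\widehat U$. Then (2) follows by adjunction.

It remains to see that $U_s$ is connected. The morphism $h\colon U\to\bA^m$ is proper. So the graded domain $\mathcal R=H^0(U,\OO_U)$ is finite over $\bC[h_1,\dots,h_m]$, and $U\to\Spec\mathcal R$ is surjective with connected fibres. Let $a_0,\dots,a_m$ be the coordinates of $\bP^m$. The projective variety $\Proj\mathcal R[a_0,\dots,a_m]$ has dimension at least $m+1$, and the elements $h_i-s_i$ and $a_j^d$ define a finite morphism from it to $\bP^{2m}$. The preimage of a linear subspace of codimension $m$ under such a morphism is connected \cite[Theorem 3.3.3]{Laz}. Thus the common zero locus of the $h_i-s_i$ is connected. This locus does not meet $\{a_0=\dots=a_m=0\}$, and $U_s$ maps properly onto it with connected fibres.
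\end{proof}

\section{A criterion near the base locus}

In this section $X$ is a smooth projective variety and $\cA\subset\cdbc{X}$ is an admissible subcategory with support $Z$. Let $P$ and $R$ be the kernels \eqref{e:kernels} of the SOD $\langle\cA,{}^\perp\cA\rangle$. By \cite{Kuz09}, the groups in the next statement are Hochschild homology groups of $\cA$.

\begin{prop}\label{p:vanishing}
One has $\Hom(P,P\otimes p_2^*\omega_X[i])=0$ for all $i<\codim Z$.
\end{prop}

\begin{proof}
Let $\alpha\colon P\to P\otimes p_2^*\omega_X[i]$ be a morphism. By Lemma \ref{l:kernels}(3), it lifts to a morphism $\alpha'\colon P\to\Delta_*\omega_X[i]$. The composition $\alpha'p$ is an element of $H^i(X\times X,\mathcal H)$, where $\mathcal H=\bR\mathcal Hom(\OO_\Delta,\Delta_*\omega_X)$. It factors through $P$, so it vanishes on the complement of $Z\times Z$. Hence it comes from the local cohomology group $H^i_{Z\times Z}(X\times X,\mathcal H)$.

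The cohomology sheaves of $\mathcal H$ are $\Delta_*(\bigwedge^b\cT_X\otimes\omega_X)$, in degrees $b\geq0$. Since $X$ is smooth, the local cohomology $H^a_Z$ of a vector bundle vanishes for $a<\codim Z$. Therefore $H^i_{Z\times Z}(X\times X,\mathcal H)=0$.

It follows that $\alpha'p=0$, and so $\alpha p=0$. Then $\alpha$ factors through $R[1]$, and $\alpha=0$ by Lemma \ref{l:kernels}(2).
\end{proof}

\begin{defin}
A \emph{twisted vector field} on a smooth variety $U$ is a section $\theta$ of $\cT_U\otimes\omega_U$, that is, a derivation $\OO_U\to\omega_U$. It is \emph{tangent} to a closed subset $Z$ if, for every local function $g$ that vanishes on $Z$, the section $\theta(g)$ also vanishes on $Z$.
\end{defin}

Twisted vector fields can be pulled back along \'etale morphisms. The first part of the following theorem is known \cite[Section 5]{Pir20}. We include it because it follows from the same vanishing.

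\begin{thm}\label{t:criterion}
Let $Z$ be the support of an admissible subcategory of $\cdbc{X}$, and let $U\subset X$ be a neighbourhood of $Z$.
\begin{enumerate}
\item If $Z\neq X$, every section of $\omega_U$ vanishes at every point of $Z$.
\item If $\codim Z\geq2$, every twisted vector field on $U$ is tangent to $Z$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\omega=p_2^*\omega_X$. The complex $\bR\mathcal Hom(P,P\otimes\omega)$ is supported on the closed set $Z\times Z$, which is contained in $X\times U$. Its cohomology on $X\times U$ is thus the same as on $X\times X$. So Proposition \ref{p:vanishing} remains true on $X\times U$, where we work from now on.

(1) Multiplication by $\sigma\in H^0(U,\omega_U)$ is a morphism $P\to P\otimes\omega$, and hence it is zero. It is also invertible where $p_2^*\sigma\neq0$. So $p_2^*\sigma$ vanishes on $\supp(P)$, and $\sigma$ vanishes on $p_2(\supp(P))=Z$.

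(2) A twisted vector field $\theta$ induces a derivation $\delta\colon\OO_{X\times U}\to\omega$ along the second factor. For an $\OO_{X\times U}$-module $F$, let $J(F)$ be the sheaf $F\oplus(F\otimes\omega)$ with the module structure
\[
g\cdot(a,b)=(ga,\;gb+a\otimes\delta g).
\]
The functor $J$ is exact, and there is a natural exact sequence
\[
0\to F\otimes\omega\to J(F)\to F\to0.
\]
Apply it to a complex representing $P$. The connecting morphism $P\to P\otimes\omega[1]$, which is the contraction of the Atiyah class of $P$ with $\theta$, is zero by Proposition \ref{p:vanishing}. Hence $J(P)\to P$ has a section in the derived category.

Let $F$ be a cohomology sheaf of $P$. Since $J$ is exact, we obtain an $\OO$-linear section $a\mapsto(a,\nabla a)$ of $J(F)\to F$. Linearity means that
\[
\nabla(ga)=g\nabla a+a\otimes\delta g.
\]
Trivialize $\omega$ locally. This formula shows that the annihilator $I$ of $F$ is stable under $\delta$. If a function $g$ vanishes on $\supp(F)$, then $g^l\in I$ for some $l\geq1$, and so $\delta^l(g^l)\in I$. On the other hand,
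\[
\delta^l(g^l)\equiv l!\,(\delta g)^l \pmod g.
\]
Hence $\delta g$ vanishes on $\supp(F)$.

Finally, let $g$ be a local function on $U$ that vanishes on $Z$. Applying the above to $p_2^*g$ and to every cohomology sheaf of $P$, we find that $\theta(g)$ vanishes on $p_2(\supp(P))=Z$.
\end{proof}

Together with Theorem \ref{t:KO}, this gives the criterion that we shall use.

\begin{cor}\label{c:criterion}
Assume that $\Bs|\omega_X|$ has codimension at least $2$. If $\cdbc{X}$ has a nontrivial SOD, then there is a nonempty closed subset $Z\subseteq\Bs|\omega_X|$ with the following property: on every neighbourhood of $Z$, all sections of $\omega_X$ vanish on $Z$ and all twisted vector fields are tangent to $Z$.
\end{cor}

\section{An auxiliary fourfold}

We construct a fourfold $Y$, a surface $S\subset Y$ and some line bundles on $Y$. The vanishing needed for the general fibres is proved in Proposition \ref{p:surface}, and the sections needed for the special fibre are produced in Proposition \ref{p:sections}.

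\subsection{A threefold with a finite group action}
Consider the binary quartics
\begin{align*}
f_1&=y_1^4+2\sqrt{-3}\,y_1^2y_2^2+y_2^4, & g_1&=x_1(x_1^3+2x_2^3),\\
f_2&=-y_1^4+2\sqrt{-3}\,y_1^2y_2^2-y_2^4, & g_2&=x_2(x_2^3+2x_1^3).
\end{align*}
Each of $f_1f_2$ and $g_1g_2$ has eight distinct roots. Give weight $1$ to $x_1,x_2,y_1,y_2$ and weight $2$ to $z_1,z_2$, and put $F_i=z_i^2-f_i(y)-g_i(x)$. We define
\[
Q=\{F_1=F_2=0\}\subset\bP(1,1,1,1,2,2),\qquad C=Q\cap\{x_1=x_2=0\}.
\]
The coordinates $x$ and $y$ have no common zero on $Q$. So $\OO_Q(1)$ is a line bundle, and they define a finite morphism $Q\to\bP^3$.

\begin{lem}\label{l:smooth}
$Q$ is a smooth threefold with trivial canonical bundle. The sections $x_1,x_2$ cut out $C$ transversally. The curve $C$ is connected of genus $5$, with $\deg\OO_C(1)=4$ and $\omega_C\simeq\OO_C(2)$.
\end{lem}

\begin{proof}
The quartic
\[
\lambda_1f_1+\lambda_2f_2=(\lambda_1-\lambda_2)(y_1^4+y_2^4)+2\sqrt{-3}\,(\lambda_1+\lambda_2)y_1^2y_2^2
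\]
has a multiple root only if $\lambda_1^3=\lambda_2^3$. In that case, after multiplying $x_2$ by a cube root of unity, $\lambda_1g_1+\lambda_2g_2$ is proportional to
\[
g_1+g_2=x_1^4+2x_1^3x_2+2x_1x_2^3+x_2^4,
\]
which has four distinct roots. So, for $(\lambda_1,\lambda_2)\neq0$, these two quartics never both have a multiple root.

Suppose that $\lambda_1dF_1+\lambda_2dF_2=0$ at a point $(x,y,z)$ of the affine cone over $Q$, with $(\lambda_1,\lambda_2)\neq0$. If one $\lambda_i$ is zero, then $x=y=0$, because the $f_i$ and $g_i$ have simple roots. If neither is zero, then $z=0$, and $x=0$ or $y=0$ by the previous paragraph. The equations $F_i=0$ then give $x=y=0$ again. In both cases the point is the vertex. The same argument, with $x=0$ throughout, applies to the cone over $C$. Since $\mathbb G_m$ acts freely on the punctured cones, smoothness and transversality follow. The remaining claims are the usual formulas for weighted complete intersections.
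\end{proof}

Let $\mathrm i=\sqrt{-1}$ and $\zeta=e^{\pi\mathrm i/4}$. Define three elements of $\mathrm{SL}_2(\bC)$ by
\begin{gather*}
\sigma_1(y)=(\zeta y_2,-\zeta^{-1}y_1),\qquad \sigma_2(y)=(\zeta^{-1}y_2,-\zeta y_1),\\
\sigma_3(y)=\tfrac{\mathrm i}{\sqrt2}\,(y_1+y_2,\;y_1-y_2).
\end{gather*}
Put $\epsilon_1=\epsilon_2=1$ and $\epsilon_3=-(1+\sqrt{-3})/2$. These are cube roots of unity, and direct substitution gives
\[
\sigma_j^2=-1,\qquad f_1\circ\sigma_j=\epsilon_jf_2,\qquad f_2\circ\sigma_j=\epsilon_j^{-1}f_1.
\]
The $\sigma_j$ generate a finite group, since they permute the eight roots of $f_1f_2$. Let $\Gamma\subset\mathrm{GL}_6(\bC)$ be the finite group generated by
\[
\gamma_j(x,y,z)=\bigl((\epsilon_jx_2,\epsilon_j^{-1}x_1),\ \sigma_j(y),\ (\epsilon_j^2z_2,-\epsilon_j^{-2}z_1)\bigr),\qquad j=1,2,3.
\]
One has $F_1\circ\gamma_j=\epsilon_jF_2$ and $F_2\circ\gamma_j=\epsilon_j^{-1}F_1$. Hence $\Gamma$ acts on $Q$, on $C$ and on $\OO_Q(1)$. The three generators have the same square, namely the central involution
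\[
\kappa(x,y,z)=(x,-y,-z).
\]

\begin{lem}\label{l:group}
The group $\Gamma$ has the following properties.
\begin{enumerate}
\item $\kappa$ has no fixed point on $Q$.
\item There is a character $\chi$ of $\Gamma$ with $\chi(\gamma_j)=\mathrm i$ for $j=1,2,3$.
\item $\Gamma$ acts trivially on $H^0(Q,\omega_Q)$.
\item $H^0(C,\omega_C)^\Gamma=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A fixed point with $(x,y)\neq0$ has $y=z=0$ or $x=z=0$. It would give a common root of $g_1,g_2$ or of $f_1,f_2$.

(2) On the coordinates $z$, the group acts through $\mu_3\rtimes\langle\varrho\rangle$, where $\mu_3$ is diagonal and $\varrho(z_1,z_2)=(z_2,-z_1)$ has order $4$. Every $\gamma_j$ maps to $\varrho$ in the quotient by $\mu_3$.

(3) The space is spanned by the residue form of the complete intersection. The element $\gamma_j$ multiplies it by the ratio of its determinants on $\bC^6$ and on $\langle F_1,F_2\rangle$. Both determinants are $-1$.

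(4) Up to a character, $H^0(C,\omega_C)$ is the representation
\[
H^0(C,\OO_C(2))=\langle z_1,z_2\rangle\oplus\langle y_1^2,y_1y_2,y_2^2\rangle.
\]
It suffices to see that neither summand has a stable line. For the first, this holds because the group acting on it is finite and nonabelian. In the second, the lines stable under $\sigma_1$ and $\sigma_2$ are spanned by $y_1y_2$ and by $y_1^2\pm\mathrm iy_2^2$, and none of them is stable under $\sigma_3$.
\end{proof}

\subsection{The fourfold and the surface}
The images of the $\gamma_j$ in $\Gamma/\langle\kappa\rangle$ are involutions that generate this group. Choose six points of $\bA^1\subset\bP^1$. By the Riemann existence theorem, there is a connected Galois cover $C'\to\bP^1$ with group $\Gamma/\langle\kappa\rangle$, branched at these points with monodromies $\gamma_1,\gamma_1,\gamma_2,\gamma_2,\gamma_3,\gamma_3$.

The stabilizer in $\Gamma$ of a point of $C'$ is either $\langle\kappa\rangle$ or a conjugate of one of the cyclic groups $\langle\gamma_j\rangle$ of order $4$. Each nontrivial subgroup of a stabilizer contains $\kappa$. By Lemma \ref{l:group}(1), the diagonal action on $Q\times C'$ is free. We obtain smooth projective varieties
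\[
S=(C\times C')/\Gamma\ \subset\ Y=(Q\times C')/\Gamma
\]
and a morphism $\rho\colon Y\to C'/\Gamma=\bP^1$.

We shall use the following line bundles on $Y$. Let $\Theta$ be the descent of $\OO_Q(1)$. Let $\tau$ be the sheaf of functions $g$ on $Q\times C'$ with $\gamma^*g=\chi(\gamma)g$ for all $\gamma\in\Gamma$, so that $\tau^4\simeq\OO_Y$. By Lemma \ref{l:group}(3), $\omega_Y$ is the descent of $\omega_{C'}$. We put
\[
D=\omega_Y\otimes\Theta.
\]
The Hurwitz formula gives $\deg\omega_{C'}=|\Gamma|/2>0$. So $D$ is ample, as its pullback $\OO_Q(1)\boxtimes\omega_{C'}$ is.

\begin{prop}\label{p:surface}
The surface $S$ satisfies:
\begin{enumerate}
\item $\bR\Gamma(S,\OO_S)=\bC$.
\item $\det N_{S/Y}\simeq(\Theta^2\otimes\tau^2)|_S$.
\item $(\Theta\otimes\tau^{2j}\otimes\rho^*\OO(l))|_S$ is acyclic for all integers $j$ and $l$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Lemma \ref{l:group}(4) and the equality $C'/\Gamma=\bP^1$, the surface has no nonzero $1$-forms. Hence $H^1(S,\OO_S)=0$. The holomorphic Euler characteristics of $C$ and $C'$ are $-4$ and $-|\Gamma|/4$. So that of $S$ is $1$, and $H^2(S,\OO_S)=0$.

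(2) The curve $C$ is cut out transversally by $x_1,x_2$, and the determinant of the representation $\langle x_1,x_2\rangle$ is $\chi^2$.

(3) The quotient $C/\langle\kappa\rangle$ has genus $3$, and $\OO_C(1)$ descends to a line bundle of degree $2$ on it. This bundle has no sections, since $\kappa$ acts by $-1$ on $H^0(C,\OO_C(1))=\langle y_1,y_2\rangle$. By Riemann--Roch it is acyclic. Thus $H^*(C,\OO_C(1))$ has no nonzero $\kappa$-invariants.

The cohomology in question is the $\chi^{2j}$-eigenspace of
\[
H^*(C,\OO_C(1))\otimes H^*(C',\OO_{\bP^1}(l)).
\]
It is zero, because $\chi^{2j}(\kappa)=1$ and $\kappa$ acts trivially on the second factor.
\end{proof}

\begin{rem}
The ingredients have classical origins. The surface $S$ is one of the surfaces with $p_g=q=0$ isogenous to a product, which were classified by Bauer, Catanese and Grunewald \cite{BCG}. The smooth members of the pencil $\langle x_1,x_2\rangle$ on $Q/\langle\kappa\rangle$ are surfaces with $K^2=2$ and $p_g=1$ of the kind studied by Catanese and Debarre \cite{CD}.
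\end{rem}

\subsection{Base loci on the fourfold}
Fix $r\geq1$ such that the four sheaves $\rho_*(D\otimes\tau^j)\otimes\OO(r)$, for $j\in\mathbb Z/4$, are globally generated. Put
\[
\Lambda=\tau\otimes\rho^*\OO(r),\qquad
\Sigma=\Bs|D\otimes\Lambda|\cap\Bs|D\otimes\Lambda^2|.
\]

\begin{prop}\label{p:sections}
With this notation:
\begin{enumerate}
\item The bundles $D\otimes\Lambda^j$, for $2\leq j\leq5$, have no common base point.
\item $\rho(\Sigma)$ is contained in the set of six branch points.
\item The sections of $\Theta\otimes\tau^2$ over $\rho^{-1}(\bA^1)$ have only finitely many common zeros on $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $c\in C'$, let $\Gamma_c$ be its stabilizer, and let $O\subset\bP^1$ be an affine open set containing its image. Let $\mathcal F$ be $\OO_{C'}$ or $\omega_{C'}$. The preimage $C'_O$ of $O$ is affine, so the restriction map
\[
\langle x,y\rangle\otimes H^0(C'_O,\mathcal F)\longrightarrow\langle x,y\rangle\otimes H^0(\Gamma c,\mathcal F|_{\Gamma c})
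\]
is surjective, where $\langle x,y\rangle$ is the space of linear forms in $x_1,x_2,y_1,y_2$. It remains surjective on $\chi^j$-eigenspaces. Consequently, any vector of $\langle x,y\rangle\otimes\mathcal F|_c$ on which $\Gamma_c$ acts by $\chi^j$ is the pullback to $Q\times\{c\}$ of a section over $\rho^{-1}(O)$. This is a section of $\Theta\otimes\tau^j$ if $\mathcal F=\OO_{C'}$, and of $D\otimes\tau^j$ if $\mathcal F=\omega_{C'}$. In the second case, for $j\geq1$, the choice of $r$ shows that the vector also comes from a global section of $D\otimes\Lambda^j$.

Suppose that $c$ does not lie over a branch point, so that $\Gamma_c=\langle\kappa\rangle$. Then $x_1,x_2$ come from sections of $D\otimes\Lambda^j$ for even $j\geq 2$, and $y_1,y_2$ do for odd $j\geq 1$. These four forms have no common zero on $Q$. This proves (2), and it proves (1) away from the six branch fibres.

Over a branch point, choose $c$ with $\Gamma_c=\langle\gamma\rangle$, where $\gamma$ is one of the $\gamma_j$. The eigenvalues of $\gamma$ are $\pm1$ on $\langle x_1,x_2\rangle$ and $\pm\mathrm i$ on $\langle y_1,y_2\rangle$. So there is a basis $(\ell_j)_{j\in\mathbb Z/4}$ of $\langle x,y\rangle$ with $\gamma^*\ell_j=\mathrm i^j\ell_j$. Since $\gamma$ acts by $-1$ on $\omega_{C'}|_c$, the form $\ell_{j+2}$ comes from a section of $D\otimes\Lambda^j$. This completes the proof of (1).

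It also shows that the preimage of $\Sigma$ in $Q\times\{c\}$ is contained in $\{\ell_3=\ell_0=0\}$. Finally, $\ell_2$ comes from a section of $\Theta\otimes\tau^2$ over $\rho^{-1}(\bA^1)$. The set $\{\ell_0=\ell_2=\ell_3=0\}$ is a fibre of the finite morphism $Q\to\bP^3$, and (3) follows.
\end{proof}

\section{Examples of families}

Fix a smooth projective variety $V$ and an integer $k\geq1$. We shall construct a family over a neighbourhood of $0\in\bA^k$ whose only indecomposable fibre lies over the origin. Lemma \ref{l:model} is used twice.

\subsection{The base}
Let $G$ be the blow-up of $Y$ along $S$, let $E$ be the exceptional divisor, and put $L=\Theta(-E)$. The pullback of $L$ to the finite cover $\mathrm{Bl}_CQ\times C'$ of $G$ is generated by $x_1,x_2$. Hence $L$ is semiample. Since $S$ has codimension $2$, we have $\omega_G\otimes L\simeq D$.

Put $W=\bP^2\times V$ and $H=\OO_{\bP^2}(1)$. Choose a very ample line bundle $A$ on $W$ such that $\omega_W\otimes A$ is very ample. Apply Lemma \ref{l:model} to the total space of $(L\boxtimes A)^{-1}$ over $G\times W$, with weight $1$. We get a smooth projective variety $B$ of dimension $\dim V+7$, finite over $G\times W\times\bP^{m'}$ for some $m'$, with
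\[
\omega_B\simeq D\otimes\cK,\qquad \cK=(\omega_W\otimes A)\boxtimes\OO_{\bP^{m'}}(e').
\]
We take the weight of the defining functions large enough that $e'\geq1$. Then $\cK$ is globally generated. We record two further properties of $B$.

\begin{enumerate}
\item[(B1)] A component of the core is a copy of $G\times W$ in $B$, with normal bundle $(L\boxtimes A)^{-1}$. We fix one such component.
\item[(B2)] The \'etale cover $B\times_Y(Q\times C')$ of $B$ is a product $\widetilde B\times C'$, on which $\Gamma$ acts diagonally.
\end{enumerate}

The first is Lemma \ref{l:model}(3). For the second, the functions that define $B$ are sections of a power of $L\boxtimes A$. On $\mathrm{Bl}_CQ\times C'\times W$ this line bundle is pulled back from $\mathrm{Bl}_CQ\times W$, and so are all its sections. Thus the equations of the cover do not depend on the point of $C'$.

\subsection{The family}
Put $M=\Lambda\otimes H$ on $B$. The bundle $M^4$ is globally generated. Let $u,v_0,v_1,v_2$ be the tautological sections of $M^{-1}$ on the total space of $(M^{-1})^{\oplus4}$. Give weight $1$ to $u$ and weight $k$ to the $v_i$. For $d$ divisible by $4k$, let $h_1,\dots,h_m$ be the functions
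\[
\mu^{d/4}u^d,\qquad \mu^{d/4k}v_i^{d/k}\quad(i=0,1,2),
\]
where $\mu$ runs over a basis of $H^0(B,M^4)$. They have weight $d$, and their common zero set is the zero section. We take $d$ so large that
\[
e:=md-m-k-2\geq3k.
\]

Let $s_1,\dots,s_m$ be general forms of degree $d$ on $\bP^m$. They have $d^m\geq k$ common zeros. Any $k$ distinct points impose independent conditions on forms of degree $k-1$. So there are forms $\phi_1,\dots,\phi_k$ of degree $k-1$ such that, writing $\phi_t=\sum t_i\phi_i$ for $t\in\bA^k$,
\begin{equation}\label{e:phi}
\text{if $t\neq0$, then $\phi_t(a)\neq0$ for some common zero $a$ of the $s_i$.}
\end{equation}

Let $\bP^1_\eta$ be a projective line with coordinates $\eta_0,\eta_1$. On $B\times\bP^1_\eta\times\bP^m$, consider the subbundle
\[
\cV_t\ \subset\ M^{-1}\otimes\bigl(\OO_{\bP^m}(1)\oplus\OO_{\bP^m}(k)^{\oplus3}\bigr)
\]
of vectors $(u,v_0,v_1,v_2)$ that satisfy
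\begin{equation}\label{e:matrix}
\begin{pmatrix}v_0&v_1+\phi_tu\\ v_1&v_2\end{pmatrix}
\begin{pmatrix}\eta_0\\ \eta_1\end{pmatrix}=0.
\end{equation}
These two linear equations are independent at every point. So $\cV_t$ has rank $2$, and its determinant is $M^{-2}\otimes\OO_{\bP^1_\eta}(-2)\otimes\OO_{\bP^m}(k+1)$. We define $X_t$ as the subscheme $\{h_1=s_1,\dots,h_m=s_m\}$ of the total space of $\cV_t$. The $X_t$ are the fibres of a scheme over $\bA^k$ which is finite over $B\times\bP^1_\eta\times\bP^m\times\bA^k$.

For $t=0$, the equations \eqref{e:matrix} leave $u$ free and say that $(v_0,v_1,v_2)$ is proportional to $(\eta_1^2,-\eta_0\eta_1,\eta_0^2)$. Hence $X_0$ is the variety $U_s$ of Lemma \ref{l:model}, where
\begin{equation}\label{e:U}
U=\text{total space of }M^{-1}\boxtimes\bigl(\OO\oplus\OO(-2)\bigr)\text{ over }B\times\bP^1_\eta,
\end{equation}
with weights $1$ and $k$.

\begin{lem}\label{l:family}
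Over a neighbourhood $T_k$ of $0\in\bA^k$, the $X_t$ form a smooth projective family with connected fibres of dimension $\dim V+10$. For $t\in T_k$ one has
\begin{equation}\label{e:canonical}
\omega_{X_t}\simeq(D\otimes\Lambda^2)\otimes\cK\otimes H^2\otimes\OO_{\bP^m}(e),
\end{equation}
and this bundle is semiample and big.
\end{lem}

\begin{proof}
The family is defined by $m$ equations in a scheme that is smooth over $\bA^k$, and $X_0$ is smooth of codimension $m$ in the central fibre. So the family is smooth along $X_0$. By properness, it is smooth over a neighbourhood $T_k$ of $0$. Its fibres there are connected because $X_0$ is. Adjunction gives $\omega_{X_t}\simeq\omega_B\otimes M^2\otimes\OO_{\bP^m}(e)$, which is \eqref{e:canonical}.

Thus $\omega_{X_t}$ is the pullback of an ample line bundle under the morphism
\[
X_t\to Y\times W\times\bP^{m'}\times\bP^m.
\]
For $t=0$, this morphism has finite fibres on the dense open set lying over $Y-S$ where $(v_0,v_1,v_2)\neq0$, because there \eqref{e:matrix} determines $\eta$. So $\omega_{X_0}$ has positive top self-intersection, and this number is constant in the family.
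\end{proof}

\subsection{The general fibre}

\begin{prop}\label{p:general}
If $t\in T_k$ and $t\neq0$, then $\cdbc{V}$ is equivalent to a proper admissible subcategory of $\cdbc{X_t}$.
\end{prop}

\begin{proof}
Choose $a$ as in \eqref{e:phi}. The variety $X_t$ contains $B\times\bP^1_\eta\times\{a\}$, inside the zero section of $\cV_t$. The differentials of the $s_i$ form a basis of the cotangent space of $\bP^m$ at $a$. So the normal bundle of this subvariety in $X_t$ is isomorphic to the restriction of $\cV_t$. Since $\phi_t(a)\neq0$, the four entries of the matrix in \eqref{e:matrix} are independent linear coordinates. Hence this restriction is $(M^{-1}\boxtimes\OO(-1))^{\oplus2}$.

Using (B1), consider the chain of smooth subvarieties
\[
Z:=E\times W\times\bP^1_\eta\ \subset\ G\times W\times\bP^1_\eta\ \subset\ B\times\bP^1_\eta\ \subset\ X_t.
\]
The normal bundle $N$ of $Z$ in $X_t$ has a filtration with quotients
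\[
N_1=\OO_E(E),\qquad N_2=(L\boxtimes A)^{-1},\qquad N_3=N_4=M^{-1}\boxtimes\OO(-1).
\]
We apply Lemma \ref{l:ff} to the projection $Z\to V$, whose fibres are $F=E\times\bP^2\times\bP^1_\eta$. The morphism $\pi\colon E\to S$ is a $\bP^1$-bundle, so $\bR\Gamma(F,\OO_F)=\bC$ by Proposition \ref{p:surface}(1).

The positive exterior powers of $N|_F$ are filtered by the line bundles $N_I=\bigotimes_{i\in I}N_i|_F$, with $\emptyset\neq I\subseteq\{1,2,3,4\}$. Each $N_I$ is an external product of line bundles on $E$, $\bP^2$ and $\bP^1_\eta$. It suffices to find an acyclic factor in each case.

\smallskip
\emph{Case 1: $I$ contains exactly one of $3$ and $4$.} The factor on $\bP^1_\eta$ is $\OO(-1)$.

\emph{Case 2: $I$ contains exactly one of $1$ and $2$.} The factor on $E$ has degree $-1$ on the fibres of $\pi$.

\emph{Case 3: $I=\{3,4\}$.} The factor on $\bP^2$ is $\OO(-2)$.

\emph{Case 4: $I=\{1,2\}$ or $I=\{1,2,3,4\}$.} The factor on $E$ is $\OO_E(2E)\otimes\Theta^{-1}\otimes\Lambda^{-2j}$, with $j=0$ or $j=1$. Since $\bR\pi_*\OO_E(2E)\simeq\det N_{S/Y}[-1]$, Proposition \ref{p:surface}(2) shows that its derived direct image on $S$ is
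\[
(\Theta\otimes\tau^2\otimes\Lambda^{-2j})|_S[-1].
\]
This is acyclic by Proposition \ref{p:surface}(3).

\smallskip
These cases cover all $I$. We obtain an admissible embedding of $\cdbc{V}$. Its image is a proper subcategory, because its support is $Z\neq X_t$.
\end{proof}

\subsection{The special fibre}

\begin{prop}\label{p:special}
One has $H^0(X_0,\omega_{X_0})\neq0$, and $\cdbc{X_0}$ is indecomposable.
\end{prop}

\begin{proof}
Let $\psi\colon X_0\to Y$ be the natural morphism. Let $X_0^c$ be the core $\{u=v_0=v_1=v_2=0\}$, which has codimension $2$ in $X_0$.

\smallskip
\emph{Step 1: the canonical base locus.} For $0\leq j\leq3$, formula \eqref{e:canonical} shows that we obtain sections of $\omega_{X_0}$ as products
\[
u^j\sigma\beta,\qquad \sigma\in H^0(Y,D\otimes\Lambda^{2+j}),\quad \beta\in H^0\bigl(X_0,\cK\otimes H^{2+j}\otimes\OO_{\bP^m}(e-j)\bigr).
\]
The same holds with $v_i$ in place of $u$ and $e-jk$ in place of $e-j$. As $e\geq3k$, the bundles of which the $\beta$ are sections are globally generated. By Proposition \ref{p:sections}(1), $\omega_{X_0}$ has no base point where $u$ or some $v_i$ is nonzero. Using also the sections with $j=0$, we get
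\[
\Bs|\omega_{X_0}|\ \subseteq\ X_0^c\cap\psi^{-1}\bigl(\Bs|D\otimes\Lambda^2|\bigr).
\]
In particular $\omega_{X_0}$ has a nonzero section, and its base locus has codimension at least $2$.

Suppose that $\cdbc{X_0}$ has a nontrivial SOD, and let $Z\subseteq\Bs|\omega_{X_0}|$ be the nonempty closed subset given by Corollary \ref{c:criterion}. By Lemma \ref{l:model}(3), there are a neighbourhood $U'$ of $X_0^c$ and an \'etale morphism $\nu\colon U'\to U$ over $B\times\bP^1_\eta$, with $U$ as in \eqref{e:U}. It maps $Z$ into the zero section.

\smallskip
\emph{Step 2: $\psi(Z)\subseteq\Sigma$.} The summand $M^{-1}$ in \eqref{e:U} gives a subbundle $M^{-1}\subset\cT_U$, spanned locally by $\partial/\partial u$. Since $\omega_U\simeq\omega_B\otimes M^2$, each section $\sigma$ of
\[
\omega_B\otimes M\simeq(D\otimes\Lambda)\otimes\cK\otimes H
\]
on $B$ defines a twisted vector field $\theta=\sigma\,\partial/\partial u$ on $U$. In local trivializations, $\theta(u)=\sigma$. The function $\nu^*u$ vanishes on $Z$, and $\nu^*\theta$ is tangent to $Z$. So $\sigma$ vanishes on $Z$. As $\cK\otimes H$ is globally generated, it follows that $\psi(Z)\subseteq\Bs|D\otimes\Lambda|$. With Step 1, this gives $\psi(Z)\subseteq\Sigma$.

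\smallskip
\emph{Step 3: $\psi(Z)$ is finite.} By Proposition \ref{p:sections}(2), $Z$ lies over the six branch points, which belong to $\bA^1$. Let $U^\circ\subset U$ and $C'^\circ\subset C'$ be the preimages of $\bA^1$. Then $\nu^{-1}(U^\circ)$ is a neighbourhood of $Z$.

Over $\bA^1$ we have $M\simeq\tau\otimes H$. So (B2) gives
\[
U^\circ\simeq(\widetilde U\times C'^\circ)/\Gamma,
\]
where $\widetilde U$ is the total space of $H^{-1}\boxtimes(\OO\oplus\OO(-2))$ over $\widetilde B\times\bP^1_\eta$. Here $\Gamma$ acts freely and diagonally, its action on the fibres of $\widetilde U$ being twisted by a character. The tangent bundle of the factor $C'^\circ$ therefore descends to a subbundle $\omega_Y^{-1}\subset\cT_{U^\circ}$. The reduced fibres of $U^\circ\to\bA^1$ are smooth divisors, and this subbundle is transverse to them, as one sees on the \'etale cover $\widetilde U\times C'^\circ$. Tensoring with the canonical bundle, we obtain a subbundle
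\[
(\Theta\otimes\tau^2)\otimes\cK\otimes H^2\ \subset\ \cT_{U^\circ}\otimes\omega_{U^\circ}.
\]

Let $\theta$ be a section of this subbundle and let $z\in Z$. Let $g$ be a local equation of the reduced fibre through $\nu(z)$. Since $Z$ lies in finitely many fibres, $\nu^*g$ vanishes on $Z$ near $z$. Hence $\theta(g)$ vanishes at $\nu(z)$. By transversality, $\theta$ itself vanishes at $\nu(z)$. As $\cK\otimes H^2$ is globally generated, every section of $\Theta\otimes\tau^2$ over $\rho^{-1}(\bA^1)$ vanishes on $\psi(Z)$. By Proposition \ref{p:sections}(3), $\psi(Z)$ is finite.

\smallskip
\emph{Step 4: conclusion.} Since $Y$ is projective, the line bundle $D\otimes\Lambda^2$ is trivial on some neighbourhood $Y'$ of the finite set $\psi(Z)$. By \eqref{e:canonical}, the restriction of $\omega_{X_0}$ to $\psi^{-1}(Y')$ is generated by its sections. But $\psi^{-1}(Y')$ is a neighbourhood of $Z$, so all these sections vanish on $Z$. This contradicts $Z\neq\emptyset$.
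\end{proof}

\subsection{The locus of indecomposable fibres}

\begin{thm}\label{t:main}
Let $V$ be a smooth projective variety, $T$ an affine variety and $T_0\subset T$ a nonempty closed subset. After replacing $T$ by an open neighbourhood of $T_0$, there is a smooth projective morphism $\cX\to T$, with connected fibres $X_t$ of dimension $\dim V+10$, such that:
\begin{enumerate}
\item If $t\in T_0$, then $\cdbc{X_t}$ is indecomposable.
\item If $t\notin T_0$, then $\cdbc{X_t}$ has a nontrivial SOD with a component equivalent to $\cdbc{V}$.
\item For every $t$, the bundle $\omega_{X_t}$ is semiample and big, and it has a nonzero section.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $k\geq1$ and a morphism $T\to\bA^k$ under which $T_0$ is the set-theoretic preimage of $0$. Replace $T$ by the preimage of $T_k$, and pull back the family of Lemma \ref{l:family}. Statements (1) and (2) are Propositions \ref{p:special} and \ref{p:general}. Statement (3) follows from Lemma \ref{l:family}, Proposition \ref{p:special} and the constancy of Hodge numbers in smooth projective families.
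\end{proof}

Taking $V=\bP^{n-10}$, $T=\bA^1$ and $T_0=\{0\}$, we obtain the following.

\begin{cor}
For every $n\geq10$ there is a smooth projective family of minimal complex $n$-folds of general type, over a smooth connected curve, such that one fibre has indecomposable derived category and every other fibre has an exceptional object.
\end{cor}

\begin{rem}
The decomposable fibres have nef canonical bundle and positive geometric genus. So these two conditions do not imply indecomposability in dimension at least $10$; compare \cite[Question D]{BBOR}.
\end{rem}

\begin{rem}
The poles allowed in Theorem \ref{t:criterion} are essential here. Take $k=1$. The subvariety $Z$ of Proposition \ref{p:general} is then contained in every fibre, including $X_0$. A global $(n-1)$-form on $X_0$ extends to the nearby fibres, where it is tangent to $Z$ by Theorem \ref{t:criterion}. By continuity, it is tangent to $Z$ on $X_0$ as well. In the same way, every global $n$-form on $X_0$ vanishes on $Z$. Hence global forms alone could not exclude $Z$ in Corollary \ref{c:criterion}.
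\end{rem}

\end{document}
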